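# Long-range order in the random-field O(n) model in dimensions five and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** Imry and Ma predicted in 1975 that a weak isotropic random field destroys the order of XY and Heisenberg ferromagnets in dimensions $d\le4$, but not in $d\ge5$. Aizenman and Wehr proved the first half. We prove that the ordered phase exists for all $d\ge5$ and $n\ge2$. The proof also covers random anisotropy in $d\ge5$ and random bonds in $d\ge3$.

## 1. Introduction

The random-field O(n) model has spins $\sigma_x\in S^{n-1}$, $n\ge2$, and Hamiltonian
$$\mathcal H(\sigma)=-\sum_{xy\text{ edge of }\mathbb Z^d}\sigma_x\cdot\sigma_y-\epsilon\sum_xh_x\cdot\sigma_x ,$$
where the $h_x$ are independent standard Gaussian vectors in $\mathbb R^n$. Twisting a region of size $L$ costs $L^{d-2}$ and gains about $\epsilon L^{d/2}$ from the field. Imry and Ma [1] therefore predicted that the lower critical dimension is four.

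**Previous results.**

- Absence of order in $d\le4$ was proved by Aizenman and Wehr [2] and quantified by Dario, Harel and Peled [3].
- For Ising spins, order in $d\ge3$ is due to Imbrie [4] and Bricmont and Kupiainen [5]. Ding and Zhuang [6] gave a short proof.
- Crawford proved order for XY spins in a *uniaxial* random field, first for Kac interactions [7] and then for nearest neighbours in $d=3$ [8]. Crawford and Ruszel [9] treated $d=2$. There the field leaves only a discrete symmetry, and a Peierls argument applies.
- Continuous symmetry breaking is known without disorder [10, 11], on the Nishimori line [12], and for the diluted XY model [13].
- Real-valued surfaces in random media are known to localize in $d\ge5$ [14, 15].

To my knowledge, order in an isotropic random field has not been proved in any dimension for any $n\ge2$.

Let $\Lambda_N=\mathbb Z^d\cap[-N/2,N/2)^d$, and let $\mathcal G_N$ be the Gibbs measure on $\Lambda_N$ with periodic boundary conditions.

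**Theorem 1.** Let $d\ge5$, $n\ge2$ and $\alpha>0$. There are $\beta_0,\theta>0$ such that the following hold for all inverse temperatures $\beta\ge\beta_0$ and all $0\le\epsilon\le\beta^{-\alpha}$.

1. Almost surely, every infinite-volume Gibbs measure $\mathcal G$ satisfies, for every $v\in\mathbb Z^d$,
$$\liminf_{N\to\infty}N^{-d}\sum_{x\in\Lambda_N}\mathcal G(\sigma_x\cdot\sigma_{x+v})\ge1-\beta^{-\theta}.$$
2. There is $m_*\ge1-\beta^{-\theta}$ such that, for each unit vector $\mathbf e$, there is almost surely a Gibbs measure under which $N^{-d}\sum_{\Lambda_N}\sigma_x\to m_*\mathbf e$ almost surely.
3. For infinitely many $N$, $\ \mathbb E\,\mathcal G_N(\sigma_x\cdot\sigma_y)\ge1-\beta^{-\theta}$ for all $x,y\in\Lambda_N$.

Dobrushin uniqueness holds at small $\beta$, so the model has a phase transition for every sufficiently small $\epsilon>0$. Together with [2], this shows that the lower critical dimension is four. The allowed field strength is $\beta^{-o(1)}$. The limit $\beta\to\infty$ at fixed $\epsilon$ is **not** covered.

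We prove a more general statement. Consider
$$\mathcal H(\sigma)=-\sum_{xy}(1+J_{xy})\,\sigma_x\cdot\sigma_y-\sum_x\mathcal V_x(\sigma_x).$$
The $J_{xy}$ are i.i.d. Independently, the $\mathcal V_x$ are i.i.d. polynomials of degree at most two, with an O(n)-invariant law. Put $\mathsf h_x=\sup_{S^{n-1}}|\mathcal V_x|+\sum_y|J_{xy}|$.

**Theorem 2.** Let $n\ge2$ and $\alpha>0$. Suppose that $d\ge5$, or that $d\ge3$ and $\mathcal V\equiv0$. There are $p,\beta_0,\theta>0$, depending only on $d,n,\alpha$, such that conclusions 1–3 hold whenever $\beta\ge\beta_0$ and $\mathbb E\,\mathsf h_0^p\le\beta^{-\alpha p}$.

Theorem 1 follows by applying Theorem 2 with $\alpha/2$.

**Method.** We use an exact block-spin renormalization whose block size is a small power of the running inverse temperature. The background field, the Gaussian forms and the split into small and large fields follow Balaban [11]. Carrying rare disorder until a later scale absorbs it follows Bricmont and Kupiainen [5].

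The large blocks make the first-order flow sufficient, and at first order the random potential contracts by the Imry–Ma factor. Gevrey norms let us absorb small terms that are only measurable. All expansion weights are kept nonnegative, which lets us absorb rare regions of arbitrarily strong disorder.

## 2. Preliminaries

### 2.1 Scales

Constants $c,C$ depend only on $d,n$. Set $\theta_1=\min(\alpha,1)/(100d)$, then choose $\theta_2\ll\theta_1$, and then $\theta_3\ll\theta_1\theta_2$. Choose an even $T$ with $(1+\theta_2)^{T/2-1}\ge100/\theta_3$. Put $\theta_4=2^{-T}$ and $s=20/\theta_4$. Finally take $\beta$ large. The symbol $o(\cdot)$ refers to $\beta\to\infty$, uniformly in the level and the volume.

Let $\kappa_0=\beta$ and $\ell_0=1$. Let $b_k$ be the least odd integer $\ge\kappa_k^{\theta_2}$, and set
$$\kappa_{k+1}=b_k^{d-2}\kappa_k,\qquad \ell_{k+1}=b_k\ell_k .$$
We usually drop the index $k$ and mark level $k+1$ by a prime. Define
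$$u=\kappa^{-\theta_1},\quad\eta=u^{5/2},\quad\bar u=\sqrt{uu'},\quad\tau=\kappa^{\theta_3},\quad R=10\lceil\tau^2\rceil,\quad\rho=\lceil\log^3\kappa\rceil,\quad\mu=c_*^{k+1}.$$
The small constant $c_*=c_*(d,n)$ is fixed in Lemma 6. Since $k=O(\log\log\kappa)$, the number $1/\mu$ is at most a power of $\log\kappa$. For each exponent $C$ occurring below, our choices give
$$(\rho/\mu)^C\le\tau,\qquad R^C\le\frac u{\bar u}=\frac{\bar u}{u'}\le b^{1/100},\qquad b^C\le u^{-1/100},\qquad\kappa^{1+\theta_2}\le\kappa'\le\kappa^2. \tag{1}$$
Multiplicative constants depending on the chosen exponents are absorbed into powers of $R$ or $b$.

Let $\mathbb T=\mathbb T_k$ be the torus $\ell_k\mathbb Z^d/N\mathbb Z^d$, rescaled to unit spacing, with the sup distance. We analyse level $k$ only when $\ell_{k+1}$ divides $N$.

A site $y\in\mathbb T'$ is identified with the block of $b^d$ sites of $\mathbb T$ centred at it. The set $y^+$ consists of $y$ and the blocks touching it. Distances involving sites of $\mathbb T'$ are measured in blocks. We write $(Qm)_y$ and $\mathrm{Var}_y\,m$ for the mean and variance of a field $m$ over $y$.

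### 2.2 Gevrey norms

Write $\hat\psi_x=\psi_x/|\psi_x|$. To differentiate a function of unit spins, we extend it by $F(\psi)=F(\hat\psi)$. Fields carry the norm $\max_x|\psi_x|$. Following Marco and Sauzin [16], define at each point
$$[F]_\lambda=\sum_{j\ge1}\frac{\lambda^j}{j!^s}|D^jF|,\qquad\|F\|_\lambda=|F|+[F]_\lambda .$$

- **(N1)** $\|FG\|_\lambda\le\|F\|_\lambda\|G\|_\lambda$, and $[F]_{t\lambda}\le t[F]_\lambda$ for $t\le1$.
- **(N2)** If $[G]_\lambda\le\lambda_1$, then $[F\circ G]_\lambda\le[F]_{\lambda_1}$.
- **(N3)** $\|DF\|_{\lambda/2}\le C_s\lambda^{-1}\|F\|_\lambda$.
- **(N4)** $\|e^F\|_\lambda\le e^F\exp(s[F]_\lambda^{1/s})$.
- **(N5)** For $\lambda_1\le\lambda$ and $i\ge1$, $\ \|F\|_{\lambda_1}\le C_{i,s}\sup\big(|F|+(\lambda_1/\lambda)^i\|F\|_\lambda\big)$. The supremum is over the ball of radius $\lambda_1$.

(N2) follows from Faà di Bruno's formula and $i!\,j_1!\cdots j_i!\le(j_1+\dots+j_i)!$ for positive $j_1,\dots,j_i$. (N4) follows from (N2) and $\sum_jt^j/j!^s\le\exp(st^{1/s})$. (N5) is the Landau–Kolmogorov inequality along lines, followed by polarization.

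Fix $\chi:\mathbb R\to[0,1]$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, with $|\chi^{(j)}|\le C^jj!^2$. The *cutoff* of an edge set $E$ is
$$\chi\Big(\frac1{|E|u^2}\sum_{e\in E}|\nabla_em|^2\Big).$$
It equals $1$ if all gradients on $E$ are at most $u$. It vanishes if one exceeds $\sqrt{2|E|}\,u$. By (N2), its $\|\cdot\|_u$ norm is at most $C$.

### 2.3 The Gaussian flow

Given quadratic forms $a_x$ and a number $\gamma'\in[\frac14,1]$, put
$$q_y(m,M)=\sum_{x\in y}a_x(m)+b^{d-2}|(Qm)_y-M_y|^2,\qquad L_y(z)=\gamma'q_y(z,0),\qquad L=\sum_yL_y.$$
These forms act componentwise on arbitrary vector or scalar fields. Let $\omega_y$ be the largest $|\nabla_eM|$ within distance $\rho$ of $y$.

**Lemma 3.** At each level there are nonnegative quadratic forms $a_x$ of range $C\log^2\kappa$, and linear maps $P,S$ of range $C\log^2\kappa$ blocks. They are deterministic and covariant under lattice symmetries. At level $0$, $a_x=\frac12\sum_{e\ni x}|\nabla_em|^2$. Moreover:

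**(a)** For $e=x\tilde x$, $\ a_x+a_{\tilde x}\ge c|\nabla_em|^2$. Also $a_x\le C\sum_e\exp(-c\,\mathrm{dist}(x,e))|\nabla_em|^2$, summed over edges within range.

**(b)** Up to forms with coefficients $O(\kappa^{-10})$, we have $q_y(PM,M)=b^{d-2}a'_y(M)$, and the $m$-gradient of $\sum_yq_y$ vanishes at $m=PM$.

**(c)** $P$ preserves constants and $\|P\|_{\infty\to\infty}\le C$. On $y^+$, $\ |\nabla PM|\le C\omega_y/b$ and $|\nabla^2PM|\le C\omega_yb^{-3/2}$.

**(d)** $S$ is symmetric, $\|S\|_{\infty\to\infty}\le b^C$, $\ \|S^{-1}\|_{2\to2}\le C$, and $\|S-(2L)^{-1/2}\|_{\infty\to\infty}\le\kappa^{-10}$.

By (a) and Poincaré's inequality,
$$L_y(z)\ge c\sum_{e\subset y}|\nabla_ez|^2+cb^{-2}\sum_{x\in y}|z_x|^2,\qquad b^{d-2}\,\mathrm{Var}_y\,z\le C\sum_{x\in y}a_x(z). \tag{2}$$

*Proof.* Let $\varpi_0=\infty$ and $1/\varpi'=1+1/(\varpi b^2)$. Thus $\varpi_k\in[\frac12,1]$ for $k\ge1$. Let $Q_k$ average over $\ell_k$-blocks of $\mathbb T_0$. Given $m$, let $\varphi$ on $\mathbb T_0$ minimize
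$$\ell^{2-d}\sum_e|\nabla_e\varphi|^2+\varpi\sum_x|(Q_k\varphi)_x-m_x|^2 .$$
Let $a_x(m)$ be the part of this energy in block $x$, with edges between blocks shared equally.

Let $\varphi'$ be the level $k+1$ minimizer for $M$. Minimizing jointly over $(\varphi,m)$ shows that (b) holds exactly with
$$(PM)_x=(Q_k\varphi')_x+\frac{(M-Q_{k+1}\varphi')_y}{1+\varpi b^2},\qquad x\in y.$$

For decay we use the Combes–Thomas bound. Suppose a symmetric matrix satisfies $\mathsf L\ge c\,l^{-2}$ and $\sum_{\tilde x}|\mathsf L_{x\tilde x}|\,|x-\tilde x|^2e^{c|x-\tilde x|/l}\le C$. Conjugating by an exponential weight of slope $c'/l$ changes its symmetric part by at most $Cc'^2l^{-2}$. Hence, for small $c'$ and all $t\ge0$,
$$\|1_A(\mathsf L+t)^{-1}1_{\tilde A}\|_{2\to2}\le C(l^{-2}+t)^{-1}e^{-c'\mathrm{dist}(A,\tilde A)/l}.$$

Apply this with $l=\ell$ to the equation for $\varphi$ with data $m=1_{\{\tilde x\}}$. On block $x$, both the root mean square of $\varphi$ and $\ell^2\sup|\Delta\varphi|$ are at most $Ce^{-c|x-\tilde x|}$. Interior estimates for the lattice Poisson equation give the same bound for $|\varphi|$, for $\ell|\nabla\varphi|$, and for $\ell^{3/2}$ times the Hölder-$\frac12$ seminorm of $\nabla\varphi$. This proves (c) and the upper bound in (a).

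The lower bound in (a) is Poincaré's inequality on two blocks. It holds for any field $\varphi$.

Now truncate the kernel of $m\mapsto\varphi$ at distance $\log^2\kappa$, adding the deleted entries to the central one so that constants are preserved. The errors are smaller than any power of $\kappa$, so (a)–(c) hold for the truncated objects.

Finally apply the Combes–Thomas bound to $L$ with $l=b$, use $L^{-1/2}=\pi^{-1}\int_0^\infty t^{-1/2}(L+t)^{-1}dt$, and truncate at $\log^2\kappa$ blocks. Since $L\le C$, this gives (d). ∎

## 3. The inductive description

Let $m^{(0)}=\sigma$ have law $\mathcal G_N$. Given $m^{(k)}=m$, draw unit vectors $M_y=m^{(k+1)}_y$ independently, with density proportional to
$$\exp\big(-\gamma'\kappa'\,|M_y-\widehat{(Qm)_y}|^2\big). \tag{3}$$
The number $\gamma'$ is chosen in §4.1. The normalization of (3) does not depend on $m$. Let $\Omega_k$ be the density of $m^{(k)}$.

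An edge is *steep* if $|\nabla_em|>u$. A site is *rough* if the ball of radius $R$ around it contains a steep edge, and *flat* otherwise. Let $B(m)$ be the set of rough sites.

A *defect* is a label with a position in $\mathbb T$ and a weight $\ge1$. Defects record rare disorder and do not depend on $m$. For a set $A$ of defects, $D(A)$ is its total weight.

Let $X\subset\mathbb T$. The pair $(X,A)$ is *admissible at range $l$* if $\mathrm{dist}(B(m)\setminus X,X\cup A)>l$. A *gas of range $l$* is a function $K(X,A)=K(X,A;m)\ge0$ on admissible pairs, measurable in $m$, with $K(\emptyset,\emptyset)=1$ and
$$K(X_1\cup X_2,A_1\cup A_2)=K(X_1,A_1)K(X_2,A_2)\quad\text{if }\mathrm{dist}(X_1\cup A_1,X_2\cup A_2)>l.$$

A **state at level $k$** consists of a deterministic $\gamma\in[\frac14,1]$, functions $r_x,g_x$, a set $\mathcal D$ of defects, and a gas $K$ of range $R^2$, with the following properties.

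**(S1)** Up to a factor independent of $m$,
$$\Omega_k(m)=e^{-\sum_xf_x(m)}\sum_{X\supset B(m)}K(X,\mathcal D),\qquad f_x=\begin{cases}\kappa(\gamma a_x+r_x)+g_x,&x\text{ flat},\\ \kappa\mu a_x,&x\text{ rough}.\end{cases}$$

**(S2)** At all unit configurations, $\|r_x\|_u\le\eta$ and $|g_x|\le\exp(-\kappa^{\theta_4})$. The $g_x$ need only be measurable.

**(S3)** For $A\subset\mathcal D$, $\ K(X,A)\le e^{-\tau|X|+D(A)}$ and $K(\emptyset,A)\ge e^{-D(A)}$.

**(S4)** The functions $r_x,g_x$, the defects at $x$, and $K(X,A)$ depend only on the spins and disorder within distance $R^3$ of $x$, respectively $X\cup A$. They are covariant under the symmetries of $\mathbb T_k$ and under O(n), acting on spins and disorder together.

A state is **fresh** if it satisfies the following stronger bounds: $\|r_x\|_u\le\eta/2$; $|g_x|\le e^{-\tau_{k-1}/3}$; the gas has range $R$; (S3) holds with $2\tau$; and (S4) holds with distance $2R$.

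**Level 0.** We have $\Omega_0\propto\exp(-\beta\sum_x(\frac12a_x+\tilde r_x))$, where
$$\tilde r_x=-\mathcal V_x(\sigma_x)-\tfrac12\sum_yJ_{xy}\,\sigma_x\cdot\sigma_y,\qquad\|\tilde r_x\|_u\le C\mathsf h_x.$$
Take $\gamma=\frac12$ and $g=0$. If $C\mathsf h_x\le\eta$, put $r_x=\tilde r_x$. Otherwise put $r_x=0$ and place a defect of weight $1+\beta\mathsf h_x$ at $x$. Set
$$K(X,A)=1_{X\subset B(m)}\prod_{x\in X}e^{-\beta((1/2-\mu)a_x+r_x)}\prod_{x\in A}e^{-\beta\tilde r_x}.$$
An admissible $X\subset B(m)$ contains at least $c|X|/R^d$ steep edges. So Lemma 3(a) gives (S3), and we have a state.

**Proposition 4.** A state at level $k$ gives a fresh state at level $k+1$, with $|\gamma'-\gamma|\le u^{1/4}$. Old defects move to their blocks, and their weights increase by $2$. Each site receives at most one newborn defect, of weight $\kappa'$, and does so with probability at most $e^{-R'}$.

Since $\sum_ku_k^{1/4}=o(1)$, all stiffnesses $\gamma$ in our construction stay close to $\frac12$.

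## 4. Proof of Proposition 4

### 4.1 Renormalizing the stiffness

Let $c_x$ be the average of $r_x$ over constant configurations. The function $\bar r=\mathbb E(r_x-c_x)$ is O(n)-invariant. It therefore vanishes at every constant configuration $\mathbf e$. So does its gradient, by homogeneity and by reflection of $\mathbf e^\perp$.

Let $\Pi$ be the projection onto $\mathbf e^\perp$. By rotation and lattice symmetry, the Hessian of $\bar r$ at $\mathbf e$, evaluated on a linear field $\tilde x\mapsto G(\tilde x-x)$, is a multiple of $|\Pi G|^2$. The same holds for $a_x$, with a multiple at least $c$. Choose $\tilde c$ so that the Hessian of $\bar r-\tilde ca_x$ vanishes on linear fields. Then $|\tilde c|\le R^C\eta/u^2\le u^{1/4}$.

Put $\gamma'=\gamma+\tilde c$. Let $\chi_x$ be the cutoff of the edges in the $R$-ball around $x$. For the rest of §4, replace
$$f_x\ \text{ by }\ f_x-\kappa c_x,\qquad r_x\ \text{ by }\ r_x-c_x-\tilde c\,\chi_xa_x .$$
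Now $\|r_x\|_u\le R^C\eta$. At flat sites $f_x=\kappa(\gamma'a_x+r_x)+g_x$, and at rough sites $f_x=\kappa(\mu a_x+O(\eta))$.

Suppose $x\in y$ and $\omega_y<\bar u$. By Lemma 3(c), on the $R^3$-ball around $x$ the field $PM$ is within $R^Cub^{-3/2}$ of an affine field of slope at most $Cu/b$. Taylor's formula at the constant $(PM)_x$ gives
$$|\mathbb E\,r_x(PM)|\le R^C\eta\,b^{-5/2}. \tag{4}$$
If $\mathcal V\equiv0$, each $r_x$ is itself invariant, and the same formula gives
$$|r_x(PM)|\le R^C\eta\,b^{-2}. \tag{5}$$

### 4.2 The background field

Define
$$H_y(m)=\kappa^{-1}\sum_{x\in y}f_x(m)+\gamma'b^{d-2}|\widehat{(Qm)_y}-M_y|^2 .$$
Let $H^\circ_y$ be the same expression with every $\kappa^{-1}f_x$ replaced by $\gamma'a_x+r_x$, and let $H^\circ=\sum_yH^\circ_y$. Both $H_y$ and $H_y^\circ$ depend on $m$ only in $y^+$.

On blocks with $\omega_y\ge\bar u$, set $\phi=PM$. On the other blocks, let $\phi$ be the result of $\lceil10/\theta_1\rceil$ steps of the iteration
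$$\phi^0=\widehat{PM},\qquad\phi^{i+1}=\big(\phi^i-S^2\nabla H^\circ(\phi^i)\big)^{\wedge}.$$
This formula has range $o(\rho)$.

Call $y$ *tame* if $\omega_{\tilde y}<\bar u$ for all $\tilde y$ within distance $\rho$. For tame $y$ and $x\in y$, put $\mathcal F_x=\partial_xH^\circ(\phi)$. With $\phi_\vartheta=\phi^0+\vartheta(\phi-\phi^0)$, put
$$E_y=H^\circ_y(\phi^0)+\sum_{x\in y}\int_0^1\partial_xH^\circ(\phi_\vartheta)\cdot(\phi-\phi^0)_x\,d\vartheta .$$

**Lemma 5.** Everywhere, $\phi-PM=O(b^Cu^{3/2})$. For tame $y$, this bound on $y^+$ and the following bounds hold in the norm $\|\cdot\|_{\bar u}$, as functions of $M$:
$$\mathcal F_x=O(\kappa^{-2}),\qquad E_y=\gamma'b^{d-2}a'_y(M)+\sum_{x\in y}r_x(PM)+O(b^Cu^3). \tag{6}$$

*Proof.* Fix $M$ with $\omega_y<\bar u$, and let $\mathbf e$ be the value of $M_y$ at this base point. All estimates are in $\|\cdot\|_{\bar u}$. Near $y$ we have $M-\mathbf e=O(u)$ and $\mathbf e\cdot(M-\mathbf e)=O(u^2)$. Hence $\phi^0=PM+O(u^2)$. Also $[\phi^0]_{\bar u}\le C\bar u$.

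Suppose $\psi(M)-\mathbf e=O(u)$ and $[\psi]_{\bar u}\le C\bar u$. By (N2) and (N3), $D^jr_x(\psi)=O(R^C\eta u^{-j})$ for $j\le2$. The other terms of $H^\circ_y$ are analytic near $\mathbf e$. Therefore
$$\tfrac12D^2H^\circ_y(\psi)[z,z]=L_y(\Pi z)+O(b^Cu^{1/2}|z|^2). \tag{7}$$
Lemma 3(b) gives $\nabla H^\circ(\phi^0)=O(b^Cu^{3/2})$. It also gives the second formula in (6) with $H^\circ_y(\phi^0)$ in place of $E_y$.

The force $\mathcal F^i=\nabla H^\circ(\phi^i)$ is orthogonal to $\phi^i$ at each site. So $\Pi\mathcal F^i=\mathcal F^i+O(u\|\mathcal F^i\|)$, and $\phi^{i+1}-\phi^i=-S^2\mathcal F^i+O(b^Cu\|\mathcal F^i\|)$. By (7) and Lemma 3(d), each step multiplies the bound on the force by $b^Cu^{1/2}\le u^{1/3}$.

This proves the claims on $\phi$ and $\mathcal F$. Both factors in the integral defining $E_y$ are $O(b^Cu^{3/2})$, which completes (6). ∎

### 4.3 Change of variables

Write $B=B(M)$. For subsets of $\mathbb T'$, write $Y\sim\tilde Y$ if their distance is at most $10\rho$. In the rest of §4, connectedness refers to this relation.

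**Cores.** Let $\mathcal B$ be a component of $B$. For $1\le i\le R'/(8\rho)$, let $U_i\subset\mathcal B$ be the $4\rho i$-neighbourhood of its steep edges. Put $\mathcal E(U)=\sum_{e\subset U}|\nabla_eM|^2$. Non-steep edges contribute at most $u'^2$ each, so $\mathcal E(U_i)\le CR'^d\mathcal E(U_1)$. By pigeonhole, some $i\ge2$ satisfies
$$\mathcal E(U_{i+1})-\mathcal E(U_{i-1})\le R'^{-1/2}\mathcal E(U_i). \tag{8}$$
Take the least such $i$ and call $U_{\mathcal B}=U_i$ the *core* of $\mathcal B$. Then
$$\mathcal E(U_{\mathcal B})\ge c\,u'^2R'^{-d}|\mathcal B|,\qquad\sum_{y\in U_{\mathcal B}}a'_y(M)\le C\mathcal E(U_{\mathcal B}). \tag{9}$$
Let $U$ be the union of the cores. Sites outside $U$, and their neighbours, are tame.

**Fluctuation variables.** Multiply the integral defining $\Omega_{k+1}(M)$ by the constant
$$\int_{(-1,\infty)^{\mathbb T}}e^{-\kappa L(t)}\prod_x(1+t_x)^{n-1}dt_x .$$
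The vectors $\psi_x=(1+t_x)m_x$ are then integrated against Lebesgue measure. Substitute
$$\psi=\phi+\zeta,\qquad\zeta=\kappa^{-1/2}S\xi,\qquad\text{and write } z=m-\phi.$$
The Jacobian is constant. Define
$$\mathcal R_y=H_y(m)-H^\circ_y(\phi)-DH^\circ_y(\phi)z,$$
$$I_{y\tilde y}=\sum_{x\in\tilde y}\Big(\partial_xH^\circ_y(\phi)\cdot z_x+\int_0^1\partial_xH^\circ_y(\phi_\vartheta)\cdot(\phi-\phi^0)_x\,d\vartheta\Big).$$
For $y\notin U$ these definitions give the identity
$$H_y=E_y+\mathcal R_y+\sum_{x\in y}\mathcal F_x\cdot z_x+\sum_{\tilde y}(I_{y\tilde y}-I_{\tilde yy}).$$
The last sum telescopes to the boundary of $U$. Put
$$w_y=\kappa L_y(t)-\kappa L_y(\zeta)+\sum_{x\in y}\xi_x\cdot\big((SLS-\tfrac12)\xi\big)_x,$$
$$v_y=w_y+1_{y\notin U}\,\kappa\Big(\mathcal R_y+\sum_{x\in y}\mathcal F_x\cdot z_x\Big),$$
$$v_{\mathcal B}=\kappa\sum_{y\in U_{\mathcal B}}H_y+\kappa\sum_{y\in\mathcal B\setminus U}E_y+\kappa\sum_{y\notin U,\ \tilde y\in U_{\mathcal B}}(I_{y\tilde y}-I_{\tilde yy})-\kappa'\mu'\sum_{y\in\mathcal B}a'_y .$$
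With $F^{\rm cl}=\kappa\sum_{y\notin B}E_y+\kappa'\mu'\sum_{y\in B}a'_y$, we obtain exactly
$$\Omega_{k+1}(M)\propto e^{-F^{\rm cl}(M)}\int e^{-\frac12\sum_x|\xi_x|^2-\sum_yv_y-\sum_{\mathcal B}v_{\mathcal B}}\sum_{X\supset B(m)}K(X,\mathcal D)\,d\xi. \tag{10}$$
Each $v_y$ or $v_{\mathcal B}$ depends on $\xi$ only within distance $\rho$ of its index.

**Small fluctuations.** Call $\xi_x$ *small* if $|\xi_x|\le2b^{2d}$. Let $y$ be tame and let $\xi$ be small within distance $\rho$ of $y$. Then $m$ has no steep edge in $y^+$, because $|\nabla\phi|\le Cu/b$ there.

Let $v^\circ_y$ be given by the formula for $v_y$ outside $U$, with $H^\circ_y$ in place of $H_y$. We have
$$z=\Pi\zeta+O(u|\zeta|),\qquad t=\mathbf e\cdot\zeta+O(u|\zeta|),\qquad L_y(\Pi\zeta)+L_y(\mathbf e\cdot\zeta)=L_y(\zeta).$$
So (6) and (7) give, at fixed $\xi$,
$$\|v^\circ_y\|_{\bar u}\le b^Cu^{1/2}\le u^{1/3}. \tag{11}$$
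If also $y\notin U$, then $v_y=v^\circ_y+\sum_{x\in y}g_x$, and hence $|v_y|\le u^{1/4}$.

### 4.4 Large fields

**Lemma 6.** Let $Y_0\subset\mathbb T'$ satisfy $Y_0\not\sim B\setminus Y_0$. Suppose $\xi$ is small within distance $\rho$ of $Y_0^c$. Let $\Sigma$ be the sum of $|\xi_x|^2$ over the $\rho$-neighbourhood of $Y_0$. Then
$$\tfrac12\Sigma+\sum_{y\in Y_0}v_y+\sum_{\mathcal B\subset Y_0}v_{\mathcal B}\ \ge\ b^{-3}\Sigma+\kappa^{1/2}|Y_0\cap B|-b|Y_0| .$$

*Proof. Step 1: blocks outside the cores.* Let $y\notin U$, and put $L^+_y=\sum_{\tilde y\subset y^+}L_{\tilde y}(z)$. By (2), $|z|^2:=\max_{x\in y^+}|z_x|^2\le Cb^2L_y^+$. For every unit field $m$,
$$H^\circ_y(m)-H^\circ_y(\phi)-DH^\circ_y(\phi)z=\gamma'\sum_{x\in y}a_x(z)+\gamma'b^{d-2}\big|\widehat{(Qm)_y}-\widehat{(Q\phi)_y}\big|^2+O(b^Cu^{1/2}|z|^2).$$
To see this, expand the squares. The cross terms differ from the corresponding terms of $DH^\circ_y(\phi)z$ by $O(b^Cu|z|^2)$, since $\nabla\phi$ and $\widehat{Q\phi}-M$ are $O(u)$. The Taylor remainder of each $r_x$ is $O(R^Cu^{1/2}|z|^2)$. For $|z|\ge\frac1{10}$, both remainder bounds follow simply from boundedness.

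For unit fields, $|(Qm)_y|^2=1-\mathrm{Var}_y\,m$. Hence
$$|(Qz)_y|\le\big|\widehat{(Qm)_y}-\widehat{(Q\phi)_y}\big|+4(\mathrm{Var}_y\,z)^{1/2}.$$

Passing from $H^\circ_y$ to $H_y$ removes $(\gamma'-\mu)a_x(m)+O(R^C\eta)$ at each rough $x\in y$. At such a site we use
$$\gamma'a_x(z)-(\gamma'-\mu)a_x(z+\phi)\ge\tfrac\mu2a_x(z)-C\mu^{-1}a_x(\phi),\qquad a_x(\phi)\le Cu^2b^{-2}.$$
On a steep edge $|\nabla z|\ge u/2$, so $y$ contains at most $CR^du^{-2}L^+_y$ rough sites. Combining these estimates with (1) and (2),
$$\mathcal R_y\ge c\mu L_y(z)-b^{-1}L^+_y-\kappa^{-2}. \tag{12}$$

*Step 2: cores.* Write $\mathcal E=\mathcal E(U_{\mathcal B})$. We always have $f_x\ge\kappa(\mu a_x-R^C\eta)$ and $|(Qm)_y-\widehat{(Qm)_y}|^2\le\mathrm{Var}_y\,m$. Therefore
$$H_y\ge c\mu\,q_y(m,M)-b^C\eta .$$
For an edge $y\tilde y$, Poincaré's inequality gives $q_y+q_{\tilde y}\ge cb^{d-2}|M_y-M_{\tilde y}|^2$. Also $L_y(z)\le2q_y(m,M)+2q_y(\phi,M)$. By Lemma 3(b), Lemma 5 and (9),
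$$\sum_{y\in U_{\mathcal B}}q_y(\phi,M)\le Cb^{d-2}\mathcal E+b^Cu^3|\mathcal B|.$$
It follows that
$$\sum_{y\in U_{\mathcal B}}H_y\ge c\mu\Big(b^{d-2}\mathcal E+\sum_{y\in U_{\mathcal B}}L_y(z)\Big)-b^C\eta|\mathcal B|. \tag{13}$$

Next let $y,\tilde y$ be touching blocks on opposite sides of the boundary of $U_{\mathcal B}$, in either order. For $x\in\tilde y$, the derivative $\partial_xH^\circ_y(\phi)$ equals $O(b^Cu^{3/2})$ plus a term of size at most $C\omega_y/b$. That term is supported on at most $\rho$ coordinate slices of $\tilde y$.

On any slice, the one-dimensional trace inequality and (2) give $\sum|z_x|^2\le CbL_{\tilde y}(z)$. Thus
$$|I_{y\tilde y}|\le\big(C\rho\,\omega_yb^{d/2-1}+b^Cu^{3/2}\big)L_{\tilde y}(z)^{1/2}+b^C\eta .$$
By (8), the sum of $\omega_y^2$ over these blocks is at most $C\rho^dR'^{-1/2}\mathcal E$. Young's inequality now bounds the total boundary term in $v_{\mathcal B}/\kappa$ by
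$$\rho^CR'^{-1/4}\Big(b^{d-2}\mathcal E+\sum_{y\in\mathcal B}L_y(z)\Big)+b^C\eta|\mathcal B| .$$
The prefactor is $o(\mu)$.

For $y\in\mathcal B\setminus U$, (6) gives $\kappa E_y-\kappa'\mu'a'_y\ge-\kappa b^C\eta$. On the core, (9) gives $\mu'\sum a'_y\le Cc_*\mu\mathcal E$. Fix $c_*$ so small that (13) absorbs this term. By (9) and (1), $\mu\mathcal E$ dominates $b^C\eta|\mathcal B|$. We conclude that
$$v_{\mathcal B}\ge c\mu\kappa\sum_{y\in U_{\mathcal B}}L_y(z)-o(\mu)\,\kappa\sum_{y\in\mathcal B}L_y(z)+\kappa^{1/2}|\mathcal B|. \tag{14}$$

*Step 3: summation.* Set $\xi=0$ outside the $\rho$-neighbourhood of $Y_0$. This does not change the claim. Let $Y^*$ be the $3\rho$-neighbourhood of $Y_0$. Then
$$\tfrac12\Sigma+\sum_{y\in Y^*}w_y=\kappa\sum_{y\in Y^*}L_y(t).$$
The field $z$ vanishes near the boundary of $Y^*$, and $|v_y|\le1$ on $Y^*\setminus Y_0$. By (12) and (14), the left side of the claim is at least
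$$c\mu\kappa\sum_{y\in Y^*}\big(L_y(z)+L_y(t)\big)+\kappa^{1/2}|Y_0\cap B|-C|Y^*| .$$
Since $|\zeta_x|\le|z_x|+|t_x|$, (2) and Lemma 3(d) bound the first term below by $c\mu b^{-2}\Sigma\ge b^{-3}\Sigma$. ∎

### 4.5 A first gas

Let $\nu$ be the probability measure on $\mathbb R^n$ proportional to $\chi(|\xi|^2/b^{4d})e^{-|\xi|^2/2}d\xi$. Define $\nu^c$ with $1-\chi$ in place of $\chi$ and the same normalizing factor.

In (10), write each Gaussian factor as a constant times $\nu+\nu^c$. Let $\Lambda$ be the set of sites where $\nu^c$ is chosen. Let $Y_0$ be the union of $B$ and the $\rho$-neighbourhood of $\Lambda$.

Multiply by the constant $e^{u^{1/4}}$ for each block. For $y\notin Y_0$, expand
$$e^{u^{1/4}-v_y}=1+\big(e^{u^{1/4}-v_y}-1\big).$$
The second term lies in $[0,3u^{1/4}]$. Call a block *active* if it lies in $Y_0$, carries this second term, or meets $X$.

For $(Y,A)$ admissible at range $10\rho$, let $W(Y,A)$ be the sum of the terms with active set $Y$, computed with $B$ replaced by $B\cap Y$ and $\mathcal D$ by $A$. In these terms $X$ is required to contain the rough sites of $m$ in $Y_0$. Blocks outside $Y_0$ that are near $Y\cup A$ contain no rough sites of $m$, so $(X,A)$ is admissible.

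Each integrand depends on $\xi$ only within distance $\rho$ of $Y\cup A$. Hence $W$ is a gas of range $10\rho$, and
$$\Omega_{k+1}\propto e^{-F^{\rm cl}}\sum_{Y\supset B}W(Y,\mathcal D).$$

By Lemma 6, the factors belonging to $Y_0$ integrate to at most
$$\exp\big(-\tfrac12b^{4d-3}|\Lambda|-\kappa^{1/2}|Y_0\cap B|+b^{d+1}|Y_0|\big).$$
Since $|Y_0|\le(3\rho)^d|\Lambda|+|Y_0\cap B|$, the sum over $\Lambda$ at fixed $Y_0$ is at most $e^{-2b|Y_0|}$. By (S3), each block meeting $X$ contributes at most $2b^de^{-\tau}$. With $\delta=5u^{1/4}$, we get
$$W(Y,A)\le\delta^{|Y|}e^{-b|Y\cap B|+D(A)},\qquad W(\emptyset,A)\ge e^{-D(A)}. \tag{15}$$

### 4.6 Small-field integrals

Let $V$ consist of at most $R^C$ tame sites, and let $V^+=\bigcup_{y\in V}y^+$. Let $\Gamma$ be a bounded measurable function of $m|_{V^+}$, defined when no edge there is steep. Set
$$\mathcal I_V\Gamma(M)=\int\Gamma(m)\,e^{-\sum_{y\in V}v^\circ_y}\prod_x\nu(d\xi_x).$$

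**Lemma 7.**

**(a)** $\|\mathcal I_V1-1\|_{\bar u}\le u^{1/4}$.

**(b)** If $\Gamma>0$ is smooth and $[\Gamma]_\lambda\le\Gamma$ for some $\lambda\le\bar u$, then $[\mathcal I_V\Gamma]_{\lambda/\rho}=o(\mathcal I_V\Gamma)$.

**(c)** $\|\mathcal I_V\Gamma\|_{\bar u}\le\exp(\kappa^{10/s})\sup|\Gamma|$.

**(d)** If $|\log\Gamma|\le\tau$, then $[\mathcal I_V\Gamma]_{\kappa^{-4}}=o(\mathcal I_V\Gamma)$.

*Proof.* Part (a) follows from (11). At fixed $\xi$, Lemma 5 gives $[m|_{V^+}]_{\bar u}\le C\bar u$. By (N1) and (N2), $[\Gamma(m)]_{\lambda/\rho}\le C\Gamma(m)/\rho$. This gives (b).

For (c) and (d), work near a base point $M_0$. Replace $\xi$ by $\xi-\Delta(M)$, where
$$\Delta(M)=\kappa^{1/2}S^{-1}\big(1_{V^+}(\phi(M)-\phi(M_0))\big),$$
restricted to the $\rho$-neighbourhood of $V$. Then $\psi|_{V^+}$ no longer depends on $M$, so no derivative falls on $\Gamma$.

We have $[\Delta]_{\bar u}\le b^C\kappa^{1/2}$. So the exponent, including its Gaussian part, has $[\cdot]_{\bar u}\le\kappa^2$, and so do the arguments of the functions $\chi$. There are at most $\kappa$ of these functions. Their product satisfies $|D^j|\le(C\kappa)^jj!^2$ as a function of its arguments.

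By (N2) and (N4), the norm of the integrand is at most $|\Gamma|$ times the Gaussian density times
$$C\exp\big(s\kappa^{2/s}+s(C\kappa^3)^{1/(s-2)}\big).$$
This gives (c).

At radius $\kappa^{-4}$, the exponent and the arguments have $[\cdot]\le\kappa^{-1}$. The product of the $\chi$'s then has bounded norm. Its derivatives vanish outside a set of Gaussian measure at most $e^{-b}=o(e^{-2\tau})$. This gives (d). ∎

For $V\not\sim B$ and $A$ located in $V$, put $Z(V,A)=\sum_{Y\subset V}W(Y,A)$ and $Z(V)=Z(V,\emptyset)$. Suppose $|V|\le R^C$. Separating the terms with $Y_0=X=\emptyset$ gives
$$Z(V,A)=Z^{\rm sf}(V,A)+O(e^{-\tau/2+D(A)}), \tag{16}$$
where
$$Z^{\rm sf}(V,A)=e^{u^{1/4}|V|}\,\mathcal I_V\Big[K(\emptyset,A)\,e^{-\sum_{y\in V}\sum_{x\in y}g_x}\Big].$$
Apply Lemma 7(c) to $\Gamma=e^{-\sum g_x}-1$. Since $10/s<\theta_4$, (S2) and Lemma 7(a) give
$$\|\log Z^{\rm sf}(V,\emptyset)\|_{\bar u}\le R^Cu^{1/4}\quad\text{whenever $V$ is tame}. \tag{17}$$

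### 4.7 Resummation with nonnegative weights

For $V\not\sim B$, Möbius inversion gives $\log Z(V)=\sum_{\mathcal C\subset V}\Phi_{\mathcal C}$. By factorization, $\Phi_{\mathcal C}=0$ unless $\mathcal C$ is connected. We claim
$$|\Phi_{\mathcal C}|\le\delta^{|\mathcal C|/2}. \tag{18}$$

We use the Kotecký–Preiss theorem [17]. If complex activities of connected sets satisfy $\sum_{\tilde Y\sim Y}|W(\tilde Y)|e^{|\tilde Y|}\le|Y|$ for all $Y$, then $\log Z(V)$ is analytic in the activities and $|\log Z(V)|\le|V|$.

Give each site a complex fugacity of modulus at most $\delta^{-2/3}$. The condition holds by (15), since at most $(C\rho^d)^j$ connected sets of size $j$ contain a given site. The coefficient $\Phi_{\mathcal C}$ collects the monomials of $\log Z(\mathcal C)$ that involve every site of $\mathcal C$. Cauchy's estimate bounds it by $|\mathcal C|(2\delta^{2/3})^{|\mathcal C|}$, proving (18).

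Set $\Phi_{\mathcal C}=0$ for $\mathcal C\sim B$. From now on $\mathcal C$ denotes a connected set. Put $R_*=R'/10$ and
$$G_y=\sum_{y\in\mathcal C\subset\mathrm{Ball}(y,R_*)}\frac{\Phi_{\mathcal C}}{|\mathcal C|}.$$
Then $\sum_yG_y=\sum_{\mathcal C}\iota_{\mathcal C}\Phi_{\mathcal C}$ with $\iota_{\mathcal C}\in[0,1]$. Call $\mathcal C$ *short* if its diameter is at most $R_*$. In that case $\iota_{\mathcal C}=1$.

Call $Y$ *anchored* if every component of $Y\cup\mathcal D$ meets $B\cup\mathcal D$. Summing over the remaining components gives the factor $\exp\sum_{\mathcal C\not\sim Y\cup\mathcal D}\Phi_{\mathcal C}$. For each non-short $\mathcal C$, multiply by the constant $\exp(\delta^{|\mathcal C|/2})$ and put
$$k_{\mathcal C}=\exp\big(\delta^{|\mathcal C|/2}+(1_{\mathcal C\not\sim Y\cup\mathcal D}-\iota_{\mathcal C})\Phi_{\mathcal C}\big)-1\in[0,3\delta^{|\mathcal C|/2}].$$
Expanding the product of the $1+k_{\mathcal C}$ gives
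$$\sum_{Y\supset B}W(Y,\mathcal D)\ \propto\ e^{\sum_yG_y}\sum_{\substack{Y\supset B\\\text{anchored}}}\ \sum_{\mathfrak C}\ W(Y,\mathcal D)\exp\Big(-\!\!\sum_{\substack{\mathcal C\text{ short}\\\mathcal C\sim Y\cup\mathcal D}}\!\!\Phi_{\mathcal C}\Big)\prod_{\mathcal C\in\mathfrak C}k_{\mathcal C}. \tag{19}$$
Here $\mathfrak C$ runs over families of non-short sets. All terms are nonnegative.

**The new gas.** Consider a component of $Y\cup\bigcup\mathfrak C\cup\mathcal D$. Call it *long* if its diameter exceeds $R_*$ and it meets $Y\cup\bigcup\mathfrak C$. In each long component, choose uniformly a maximal subset with mutual distances $>R_*$. Let $X\subset\mathbb T'$ be the union of these subsets and $Y\cap B$.

For $(X,A)$ admissible at range $R'$, define $K'(X,A)$ as follows. In the double sum of (19), replace $\mathcal D$ by $A$ and $B$ by $X\cap B$, keeping the same $\Phi_{\mathcal C}$. Weight each term by the probability that it produces $X$. Everything in a contributing term lies within $R_*$ of $X\cup A$. Hence $K'$ is a gas of range $R'$.

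The balls of radius $R_*/2$ around the chosen points of a component are disjoint. Each contains at least $R_*/(20\rho)\ge3\tau'$ points of that component. Therefore
$$3\tau'|X|\le3\tau'|Y\cap B|+|Y|+\sum_{\mathcal C\in\mathfrak C}|\mathcal C|+|A| .$$
Insert this bound, use (15), (18) and $b\ge3\tau'$, and sum freely over $Y$ and $\mathfrak C$ within $R_*$ of $X\cup A$. Since $\delta^{1/3}R_*^d=o(1)$,
$$K'(X,A)\le e^{-3\tau'|X|+D(A)+|A|+o(|X|+|A|)}.$$
The term $Y=\mathfrak C=\emptyset$ gives $K'(\emptyset,A)\ge e^{-D(A)-|A|}$. After increasing each defect weight by $2$, these are the fresh bounds in (S3), with room to spare.

**Light defects.** We record a formula for §5. Let $A\subset\mathcal D$ have old weight $D(A)\le\tau/10$, and let $(\emptyset,A)$ be admissible for $M$. Let $V$ be the $3R_*$-neighbourhood of $A$. Then
$$\frac{Z(V,A)}{Z(V)}=\sum_{Y\subset V\text{ anchored to }A}W(Y,A)\exp\Big(-\sum_{\mathcal C\subset V,\ \mathcal C\sim Y\cup A}\Phi_{\mathcal C}\Big).$$
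We obtain $K'(\emptyset,A)$ from this sum by deleting the non-short $\mathcal C$ and those $Y$ that create a long component. All deleted sets have at least $\tau'$ sites, so the difference is at most $e^{-\tau'+D(A)}$.

Define the averaging operator $\mathcal P_A\Gamma=\mathcal I_V\Gamma/\mathcal I_V1$. Then (16) and the lower bound in (S3) give
$$\log K'(\emptyset,A)=\log\mathcal P_A\big[K(\emptyset,A)\big]+O\big(e^{-\tau/4}+\kappa\sup|g|\big). \tag{20}$$

### 4.8 The Imry–Ma contraction

Suppose $\mathrm{dist}(y,B)>2R_*$. Order $\mathrm{Ball}(y,R_*)$ uniformly at random, and let $V$ be the set of predecessors of $y$. The site $y$ is last in a set $\mathcal C\ni y$ with probability $1/|\mathcal C|$. So, as in Shapley's formula, $G_y$ is the average of $\log Z(V\cup\{y\})-\log Z(V)$.

Define $G^{\rm sf}_y$ by the same average with $Z^{\rm sf}$. This makes sense whenever the ball is tame. By (17), $\|G^{\rm sf}_y\|_{\bar u}\le R^Cu^{1/4}$.

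Put $g'_y=G^{\rm sf}_y-G_y$ if $\mathrm{dist}(y,B)>2R_*$, and $g'_y=0$ otherwise. By (16), $|g'_y|\le e^{-\tau/3}$.

For each $y$ within $2R_*$ of $X\cap B$, multiply $K'(X,A)$ by $\exp(G_y-1_{y\notin B}G^{\rm sf}_y)$. This preserves factorization and costs only $e^{o(|X|)}$.

Now (S1) holds at level $k+1$, with the remainder $\tilde r_y$ defined by
$$\kappa'(\gamma'a'_y+\tilde r_y)=\kappa E_y-G^{\rm sf}_y .$$
By (6), in the norm $\|\cdot\|_{\bar u}$,
$$\tilde r_y=\Psi_y+O(b^Cu^3),\qquad\Psi_y(M)=b^{2-d}\sum_{x\in y}r_x(PM),\qquad\|\Psi_y\|_{\bar u}\le b^2R^C\eta .$$

The map $P$ is deterministic. By (S4), the sum defining $\Psi_y$ splits into $R^C$ sums of independent terms, each term bounded by $R^C\eta$. For fixed $M$, Hoeffding's inequality gives
$$|\Psi_y-\mathbb E\Psi_y|\le R^C\eta\,b^{2-d/2}$$
except with probability $e^{-R^3}$. **For $d\ge5$ the factor $b^{2-d/2}$ is at most $b^{-1/2}$.** If $\mathcal V\equiv0$, then (5) improves the factor to $b^{-d/2}$.

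The function $\Psi_y$ depends on at most $C\rho^d$ spins. Take a union bound over a $\kappa^{-1}$-net, and add the estimate (4) on the mean. With probability at least $1-e^{-R'}$,
$$\sup_{\omega_y<\bar u}|\Psi_y|\le R^C\eta\,b^{-1/2}.$$

Let $\chi'_y$ be the level $k+1$ cutoff of the edges in the $R'$-ball around $y$. On its support the gradients are at most $R^Cu'\ll\bar u$. Apply (N5) with $i=\lceil10/\theta_1\rceil$, for which $(u'/\bar u)^i\le b^{-5}$. On the above event,
$$\|\chi'_y\tilde r_y\|_{u'}\le R^C\eta\,b^{-1/2}+b^Cu^3\le\eta'/2,$$
because $\eta'\ge\eta b^{-1/20}$.

If $\|\chi'_y\tilde r_y\|_{u'}\le\eta'/2$ everywhere, put $r'_y=\chi'_y\tilde r_y$. Otherwise put $r'_y=0$ and create a defect of weight $\kappa'$ at $y$. Whenever this defect belongs to $A$, include the factor $\exp(-\kappa'\tilde r_y1_{y\notin B})$ in $K'(X,A)$. We always have $|\tilde r_y|\le1$, so (S3) is preserved.

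Every operation above is covariant, and its output has dependence range at most $2R'$. This proves Proposition 4. ∎

## 5. Removing defects

We iterate Proposition 4, and after every $T$ steps we remove defects. Let $k$ be a multiple of $T$. In this section, parameters without an index refer to level $k+T$.

Link two defects of the fresh state at level $k+T$ if they are within distance $R$. Call a component $A$ *removable* if all its defects were present at level $k$ and $D(A)\le\kappa_k^7$. Its diameter is then at most $\kappa_k^7R\le R^{3/2}$.

**Lemma 8.** There is a state at level $k+T$ whose defects are exactly those in non-removable components.

*Proof.* Put $j_0=k+T/2$. By the choice of $T$,
$$\tau_{j_0-1}\ge\kappa_k^{100},\qquad u\le\kappa_{j_0}^{-100},\qquad\kappa^{\theta_4}\le\kappa_k .$$
Let $A$ be removable. Then (20) applies at every step from $j_0$ to $k+T$, and the states at these levels are fresh.

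Start from $K(\emptyset,A)$ at level $j_0$, and apply the successive operators $\mathcal P_A$. Call the result $\Gamma_A$. The operators are positive and preserve constants, so the errors in (20) add. Thus $|\log\Gamma_A|\le\kappa_k^7$. Whenever $(\emptyset,A)$ is admissible at level $k+T$,
$$K(\emptyset,A)=\Gamma_A\,e^{-g_A},\qquad|g_A|\le e^{-2\kappa_k}.$$
Set $g_A=0$ otherwise.

By Lemma 7(d), the first application of $\mathcal P_A$ yields a function with $[\Gamma]_\lambda\le\Gamma/2$ for $\lambda=\kappa_{j_0}^{-4}$. By Lemma 7(b), each later application, from level $j$ to $j+1$, preserves this bound with $\lambda$ replaced by $\min(\lambda,\bar u_j)/\rho_j$. The final radius is at least $u$. Hence $[\log\Gamma_A]_u\le1$ whenever all gradients within $R/2$ of $A$ are below $\bar u_{k+T-1}$.

Let $\chi_A$ be the cutoff of those edges. Distribute $-\kappa^{-1}\chi_A\log\Gamma_A$ equally among the $r_x$ at the sites occupied by $A$. Distribute $g_A$ in the same way among the $g_x$. Since the state was fresh and $C\kappa_k^7/\kappa\le\eta/2$, (S2) holds.

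Let $\Gamma^*_A$ be the factor by which this multiplies $e^{-\sum f_x}$. Then $|\log\Gamma^*_A|\le2\kappa_k^7$, and $\Gamma^*_A=K(\emptyset,A)$ when $(\emptyset,A)$ is admissible.

Let $\mathcal A(X)$ be the family of removable components within distance $R$ of $X$. It has at most $3^d|X|$ members. For a set $\tilde A$ of remaining defects, define
$$\tilde K(X,\tilde A)=K\Big(X,\tilde A\cup\bigcup\mathcal A(X)\Big)\Big/\prod_{A\in\mathcal A(X)}\Gamma^*_A .$$
This is a gas of range $R^2$. For $X\supset B(m)$, every other removable component factors out of $K(X,\mathcal D)$ as $\Gamma^*_A$. So (S1) holds with $\tilde K$.

Finally, (S3) holds because $3^{d+1}\kappa_k^7\le\tau$. The construction is covariant and has dependence range at most $R^2$, which gives (S4). ∎

**Lemma 9.** If $p$ is large enough, the total defect weight at a site of level $j$ has mean at most $\frac12$ and $L^2$ norm at most $\kappa_j^6$.

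*Proof.* A level $j$ site carries at most $2\ell_j^d\le2\kappa_j^3$ defects. Each was born with weight $1+\beta\mathsf h_x$, or with weight at most $\kappa_j$, and has since gained at most $2j$. This gives the $L^2$ bound.

Let $\pi_j$ be the probability that a given level $j$ site carries a defect, after removal if $T$ divides $j$. Put $\Theta=2^{T+2}$ and take $p\ge\max(10\Theta^2,20\Theta/\alpha)$. We claim that $\pi_k\le\kappa_k^{-10\Theta}$ for all multiples $k$ of $T$. For $k=0$ this is Markov's inequality.

Suppose a site at level $k+T$ keeps a defect. The ball of radius $R^2$ around it covers at most $\kappa_k^\Theta$ sites of $\mathbb T_0$. One of the following must occur in this ball:

- a defect is born at one of the levels $k+1,\dots,k+T$;
- some $\mathsf h_x$ exceeds $\kappa_k$;
- at least $\kappa_k$ sites of level $k$ carry defects.

Indeed, otherwise each occupied level $k$ site contributes weight at most $\kappa_k^6$. The total weight in the ball is then at most $\kappa_k^7$, and the component is removable.

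In the third case we can select $\Theta$ of these sites at mutual distances above $3R_k^3$. By (S4), the events that they carry defects are independent. Therefore
$$\pi_{k+T}\le T\kappa_k^\Theta e^{-R_k}+\kappa_k^{\Theta-p}+(\kappa_k^\Theta\pi_k)^\Theta\le3\kappa_k^{-9\Theta^2}\le\kappa_{k+T}^{-10\Theta}.$$
This proves the claim. At the intermediate levels, a union bound gives $\pi_j\le2\kappa_j^{-36}$. Cauchy–Schwarz now bounds the mean. ∎

## 6. Proof of Theorem 2

Take $\theta=\theta_1$. Fix $k$ and let $\ell_k$ divide $N$. We have constructed states at all levels $j<k$. For the last kernel (3), use $\gamma'=\frac12$.

At any level $j<k$, (S1)–(S3) give
$$e^{-\sum f_x}\sum_{X\supset B(m)}K(X,\mathcal D)\le\exp\Big(-\kappa\mu\sum_xa_x+(\kappa\eta+2)|\mathbb T|+D(\mathcal D)\Big).$$
If all spins are within $1/\kappa$ of a fixed vector, the term $X=\emptyset$ bounds the left side below by $\exp(-(\kappa\eta+2)|\mathbb T|-D(\mathcal D))$. Such configurations have volume at least $\kappa^{-n|\mathbb T|}$. Hence
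$$\int e^{\kappa\mu\sum_xa_x(m)}\,\Omega_j(m)\,dm\le e^{3\kappa\eta|\mathbb T|+2D(\mathcal D)}.$$

Now start the chain (3) from any law $\mathcal G^*\le e^\Delta\mathcal G_N$. Let $\langle\cdot\rangle$ denote the average over this chain and over a uniformly chosen site. Jensen's inequality gives
$$\langle a_x(m^{(j)})\rangle\le\frac1{\mu_j}\Big(3\eta_j+\frac{2D(\mathcal D_j)+\Delta}{\kappa_j|\mathbb T_j|}\Big). \tag{21}$$

Suppose that $2D(\mathcal D_j)+\Delta\le3|\mathbb T_j|$ for all $j<k$. Then the right side of (21) is at most $u_j^2$. Regard each $m^{(j)}$ as a piecewise constant field on $\mathbb T_0$. By (2) and (3),
$$\langle|m^{(j)}-m^{(j+1)}|^2\rangle\le Cb_j^2u_j^2+C/\kappa_{j+1}\le u_j^{3/2}.$$
Summing over the levels,
$$\langle|\sigma-m^{(k)}|^2\rangle^{1/2}\le\sum_ju_j^{3/4}\le\tfrac14\beta^{-\theta/2}. \tag{22}$$

**Conclusion 3.** Take $N=\ell_k$ and $\Delta=0$. Average (21) over the disorder and use Lemma 9. Then (22) holds with the disorder average included. Here $m^{(k)}$ is a single vector. The triangle inequality and translation invariance give the claim.

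**Conclusion 1.** By Lemma 9 and (S4), $D(\mathcal D_j)/|\mathbb T_j|$ has mean at most $\frac12$ and variance $O_j(N^{-d})$. By Borel–Cantelli, almost surely it is at most $1$ for all large multiples $N$ of $\ell_k$.

The marginal on $\Lambda_N$ of any Gibbs measure is at most $e^\Delta\mathcal G_N$, where $\Delta$ is $4\beta$ times the sum of $1+|J_e|$ over edges leaving $\Lambda_N$. Almost surely $\Delta=o(N^d)$ as $N\to\infty$. So (22) holds for all Gibbs measures simultaneously, once $N$ is large.

The sites $x$ and $x+v$ lie in the same $\ell_k$-block except for a fraction $d|v|/\ell_k$ of the $x$. Let $N\to\infty$, and then $k\to\infty$. Restricting $N$ to multiples of $\ell_k$ does not affect the lower limit.

**Conclusion 2.** Take a subsequential limit, along $N=\ell_k$, of the joint law of the disorder and the spins. It is invariant under translations. Conditionally on the disorder it is a Gibbs measure, because the specification is local and continuous.

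By the ergodic theorem, $\bar\sigma=\lim N^{-d}\sum_{\Lambda_N}\sigma_x$ exists almost surely. Conclusion 3 gives $\mathbb E|\bar\sigma|^2\ge1-\beta^{-\theta}$. The conditional law of $\bar\sigma$ is a translation-invariant function of the i.i.d. disorder, so it is deterministic.

Conditioning a Gibbs measure on the tail variable $\bar\sigma$ gives Gibbs measures. By Fubini's theorem, there is a deterministic vector $\mathbf m$ with $|\mathbf m|\ge1-\beta^{-\theta}$ such that, almost surely, some Gibbs measure has $\bar\sigma=\mathbf m$ with probability one. The law of the disorder is O(n)-invariant, so the same holds for every rotation of $\mathbf m$. ∎
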